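\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz,hyperref}

\newcommand{\add}{\mathsf{add}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\non}{\mathsf{non}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\Mwf}{\mathcal M}
\newcommand{\Nwf}{\mathcal N}
\newcommand{\Iwf}{\mathcal I}
\newcommand{\Fwf}{\mathcal F}
\newcommand{\Cwf}{\mathcal C}
\newcommand{\bfrak}{\mathfrak b}
\newcommand{\cfrak}{\mathfrak c}
\newcommand{\dfrak}{\mathfrak d}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\F}{\mathbb F}
\newcommand{\baire}{\omega^\omega}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\kL}{\mathsf L}
\newcommand{\kD}{\mathsf D}
\newcommand{\kR}{\mathsf R}
\newcommand{\kE}{\mathsf E}
\newcommand{\kW}{\mathsf W}
\newcommand{\kC}{\mathsf C}
\DeclareMathOperator{\Kn}{Kn}
\DeclareMathOperator{\Rd}{Rd}
\DeclareMathOperator{\Sc}{Sc}
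\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\MI}{I}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{clm}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\newtheorem{question}[equation]{Question}
\newtheorem{teorema}{Theorem}
\renewcommand{\theteorema}{\Alph{teorema}}
\newtheorem{corolario}[teorema]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Cicho\'n's maximum with $\cov(\Mwf)<\non(\Mwf)$]
{Cicho\'n's maximum with $\cov(\Mwf)<\non(\Mwf)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We force ten different values in Cicho\'n's diagram together with $\cov(\Mwf)<\non(\Mwf)$, which answers a question of Goldstern, Kellner, Mej\'ia and Shelah. This is done for $53$ of the $57$ candidate orders, without large cardinals. More generally, over a model of GCH we determine all assignments of regular cardinals to the diagram that a ccc poset can force. The main tool is a ccc construction that increases the additivity of the null ideal while keeping $\cov(\Mwf)$ below $\non(\Mwf)$.
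\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the values that the cardinal characteristics of measure and category can take simultaneously. We concentrate on the case $\cov(\Mwf)<\non(\Mwf)$, and on separating the two ends of Cicho\'n's diagram from $\aleph_1$ and from the continuum in that case.

Let $\Nwf$ and $\Mwf$ be the ideals of null and of meager subsets of $2^\omega$. For either ideal $\Iwf$, the cardinals $\add(\Iwf)$, $\cov(\Iwf)$ and $\cof(\Iwf)$ are the least sizes of a subfamily of $\Iwf$ whose union is not in $\Iwf$, whose union is $2^\omega$, and which is cofinal in $\Iwf$, respectively. The least size of a set outside $\Iwf$ is $\non(\Iwf)$. As usual, $\bfrak$ and $\dfrak$ are the least sizes of an unbounded and of a dominating family in $\langle\baire,\leq^*\rangle$, and $\cfrak=2^{\aleph_0}$. Figure~\ref{fig} shows the classical inequalities.

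\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=2.3,yscale=1.1]
\small
\node (a) at (-0.7,0)[left] {$\aleph_1$};
\node (an) at (0,0) {$\add(\Nwf)$};
\node (cn) at (0,2) {$\cov(\Nwf)$};
\node (am) at (1,0) {$\add(\Mwf)$};
\node (b) at (1,1) {$\bfrak$};
\node (nm) at (1,2) {$\non(\Mwf)$};
\node (cm) at (2,0) {$\cov(\Mwf)$};
\node (d) at (2,1) {$\dfrak$};
\node (fm) at (2,2) {$\cof(\Mwf)$};
\node (nn) at (3,0) {$\non(\Nwf)$};
\node (fn) at (3,2) {$\cof(\Nwf)$};
\node (c) at (3.7,2)[right] {$\cfrak$};
\foreach \s/\t in {a/an,an/cn,an/am,cn/nm,am/b,b/nm,am/cm,b/d,nm/fm,cm/d,d/fm,cm/nn,fm/fn,nn/fn,fn/c}
 \draw[->] (\s)--(\t);
\end{tikzpicture}
\caption{Cicho\'n's diagram. Arrows stand for $\leq$. In addition, $\add(\Mwf)=\min\{\bfrak,\cov(\Mwf)\}$ and $\cof(\Mwf)=\max\{\dfrak,\non(\Mwf)\}$.}
\label{fig}
\end{figure}

Every assignment of $\aleph_1$ and $\aleph_2$ that respects the figure is consistent~\cite[Ch.~7]{BJ}. \emph{Cicho\'n's maximum} is the statement that the ten entries other than $\add(\Mwf)$ and $\cof(\Mwf)$, including $\aleph_1$ and $\cfrak$, are pairwise different. Goldstern, Kellner and Shelah~\cite{GKS} proved its consistency from large cardinals, Kellner, Shelah and T\u{a}nasie~\cite{KST} obtained a second order, and Goldstern, Kellner, Mej\'ia and Shelah~\cite{GKMS} removed the large cardinals. Further separations, involving the strong measure zero ideal, are due to Brendle, Cardona and Mej\'ia~\cite{BCM2} and to Cardona, Repick\'y and Shelah~\cite{CRS}. All these models come from finite support iterations and satisfy $\non(\Mwf)\leq\cov(\Mwf)$.

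Much less is available when $\cov(\Mwf)<\non(\Mwf)$. The creature construction of~\cite{FGKS} gives five values, with $\dfrak=\aleph_1$. Brendle's shattered iterations~\cite{Br} give $\aleph_1<\cov(\Mwf)<\non(\Mwf)$. Their chain condition is obtained from strictly positive finitely additive measures. Such algebras do not increase $\add(\Nwf)$, by a theorem of Kamburelis~\cite{Ka}, and neither do the more general $\sigma$-$\bar\rho$-linked posets of~\cite{CRS}. Of the $61$ strict orders compatible with the diagram, $57$ have $\cov(\Mwf)<\non(\Mwf)$. This leads to two problems, the first of which is~\cite[Question~3]{GKMS}.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} Is some order of Cicho\'n's maximum with $\cov(\Mwf)<\non(\Mwf)$ consistent?
\item\label{Q2} Which assignments of regular cardinals to the whole diagram can be forced?
\end{enumerate}

We answer~\ref{Q1} positively and solve~\ref{Q2} for ccc extensions of models of GCH. Call $\langle\theta_1,\dots,\theta_8,\lambda\rangle$ a \emph{constellation} if the $\theta_i$ are uncountable regular cardinals, $\lambda=\lambda^{\aleph_0}$, and
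\[
\theta_1\leq\theta_i\leq\theta_8\leq\lambda\ \text{ for all }i,\qquad
\theta_2,\theta_3\leq\theta_4,\qquad \theta_3\leq\theta_6,\qquad \theta_5\leq\theta_6,\theta_7 .
\]
A poset \emph{forces the constellation} if it forces
\begin{gather*}
\add(\Nwf)=\theta_1,\quad\cov(\Nwf)=\theta_2,\quad\bfrak=\theta_3,\quad\non(\Mwf)=\theta_4,\\
\cov(\Mwf)=\theta_5,\quad\dfrak=\theta_6,\quad\non(\Nwf)=\theta_7,\quad\cof(\Nwf)=\theta_8,\quad\cfrak=\lambda .
\end{gather*}
Our main result is the following.

\begin{teorema}\label{thmA}
Assume that a constellation satisfies
\begin{equation}\label{restr}
\theta_2<\theta_5\Rightarrow\theta_3\leq\theta_7
\qquad\text{and}\qquad
\theta_4<\theta_7\Rightarrow\theta_2\leq\theta_6 .
\end{equation}
Then some ccc poset forces it.
\end{teorema}

Condition~\eqref{restr} is automatic when only two values occur, but it cannot be omitted. The reason is a short argument with closed null sets, based on the work of Bartoszy\'nski and Shelah~\cite{BS}.

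\begin{teorema}\label{thmB}\
\begin{enumerate}[label=\rm(\alph*)]
\item If $\cov(\Nwf)<\cov(\Mwf)$, then $\bfrak\leq\non(\Nwf)$.
\item Assume that $\non(\Mwf)<\aleph_{\omega_1}$, or that $\non(\Mwf)$ is regular and the universe is a ccc extension of a model of GCH. If $\non(\Mwf)<\non(\Nwf)$, then $\cov(\Nwf)\leq\dfrak$.
\end{enumerate}
\end{teorema}

\begin{corolario}\label{corC}
Under GCH, a constellation is forced by some ccc poset iff it satisfies~\eqref{restr}. Exactly $57$ orders of Cicho\'n's maximum are consistent with $\cfrak<\aleph_{\omega_1}$, and $53$ of them satisfy $\cov(\Mwf)<\non(\Mwf)$.
\end{corolario}

For instance, it is consistent that
\[
\aleph_1<\add(\Nwf)<\cov(\Mwf)<\non(\Nwf)<\bfrak<\dfrak<\cov(\Nwf)<\non(\Mwf)<\cof(\Nwf)<\cfrak .
\]

We add a family of reals, each generic in a suitable sense over a prescribed set of the others. The indexing by products of cardinals is modelled on~\cite{GKMS}. The idea of keeping random reals generic over partial generics comes from~\cite{Br}. The requirements are circular, so we do not iterate. Instead, a Banach--Mazur type game builds a joint probability law for the reals, and we force with the Baire sets modulo those that are null for every generic law.

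The difficulty is the chain condition. Two slaloms that see independent random reals have to capture the same new objects without exchanging information. We achieve this by hiding each of two conditions among many copies of itself. This creates new dependencies, which we remove in finitely many steps by using Reed--Solomon codes~\cite{RS} of decreasing dimension.

\emph{Plan of the paper.} Section~\ref{sec:pre} fixes the combinatorial characterizations and proves Theorem~\ref{thmB}. Section~\ref{sec:game} introduces the game. The genericity of the reals is proved in Section~\ref{sec:gen}, and the chain condition in Section~\ref{sec:ccc}. We deduce Theorem~\ref{thmA} and Corollary~\ref{corC} in Section~\ref{sec:appl}, and list some questions in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:pre}

Define by recursion on $n$ the finite sets $T(n)=\prod_{m<n}f(m)$ and $\Sigma(n)=f(n)\times2^{T(n)}$, and the numbers
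\[
h(n)=(n+1)\prod_{m<n}|\Sigma(m)|^n,\quad b(n)=2^nh(n),\quad K(n)=2^{b(n)},\quad f(n)=2^n\prod_{m\leq n}K(m).
\]
Let $\langle C^n_k\mid k<\omega\rangle$ list the clopen subsets of $2^\omega$ of measure ${\leq}2^{-n}$. The sets $N_y=\limsup_nC^n_{y(n)}$, for $y\in\baire$, are cofinal in $\Nwf$.

\begin{definition}\label{kinds}
There are six \emph{kinds} of reals. The table gives the possible \emph{digits} $x(n)$ of a real $x$ of each kind, and says when $x$ \emph{handles} $y\in\baire$.
\begin{center}
\begin{tabular}{lll}
$\kL$ & $x(n)\in[\omega]^{\leq n}$ & $\forall^\infty n\colon y(n)\in x(n)$\\
$\kD$ & $x(n)\in\omega$ & $y\leq^*x$\\
$\kR$ & $x(n)=(\gamma_n,\beta_n)\in\Sigma(n)$ & $\langle\beta_n(\gamma\rs n)\mid n<\omega\rangle\notin N_y$\\
$\kE$ & $x(n)=(\gamma_n,\beta_n)\in\Sigma(n)$ & $\forall^\infty n\colon y(n)\neq\gamma_n$\\
$\kW$ & $x(n)\in[b(n)]^{\leq h(n)}$ & $\exists^\infty n\colon(y(n)\bmod b(n))\in x(n)$\\
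$\kC$ & $x(n)\in[\omega]^{\leq n}$ & $\exists^\infty n\colon y(n)\in x(n)$
\end{tabular}
\end{center}
\end{definition}

The next fact collects standard characterizations, see~\cite[Ch.~2]{BJ}. For $\kW$ it uses that $\sum_nh(n)/b(n)<\infty$.

\begin{fact}\label{char}
Associate with the kinds $\kL,\kD,\kR,\kE,\kW,\kC$, in this order, the pairs
\begin{gather*}
(\add(\Nwf),\cof(\Nwf)),\quad(\bfrak,\dfrak),\quad(\cov(\Nwf),\non(\Nwf)),\\
(\non(\Mwf),\cov(\Mwf)),\quad(\non(\Nwf),\cov(\Nwf)),\quad(\cov(\Mwf),\non(\Mwf)).
\end{gather*}
Let $\kappa$ be uncountable, and let $Y$ be a set of reals of a kind with pair $(\mathfrak x,\mathfrak y)$. If any fewer than $\kappa$ members of $\baire$ are handled by a single member of $Y$, then $\kappa\leq\mathfrak x$ and $\mathfrak y\leq|Y|$.
\end{fact}

A Baire set or function on a product of Polish spaces is a Borel one that depends on a countable set of coordinates, its \emph{support}. It is reinterpreted in forcing extensions by its code. The distance between probability laws is always the total variation distance.

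We use the following properties of the mutual information $\MI(Y;U)$ of random variables with values in Polish spaces, see~\cite{Pi}.
\begin{itemize}
\item It does not increase when a function is applied to $Y$ or to $U$.
\item $\MI(Y;(U,U'))\leq\MI(Y;U)+\ln K$ if $U'$ takes at most $K$ values.
\item $\sum_{k<l}\MI(Z_k;U)\leq\MI((Z_k)_{k<l};U)$ if the $Z_k$ are independent.
\item $\MI(Y;(U_n)_{n<\omega})=\sup_l\MI(Y;(U_n)_{n<l})$.
\item If $\MI(Y;U)<\infty$, then the law of $(Y,U)$ is absolutely continuous with respect to the product of its marginals.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $y,g\in\baire$ choose $y^g\in\baire$ with $C^n_{y^g(n)}=\bigcup_{n<k\leq g(n)}C^k_{y(k)}$. For $r\in N_y$ let $g_{r,y}(n)$ be the least $k>n$ with $r\in C^k_{y(k)}$. Then
\begin{equation}\label{closed}
\text{if $g_{r,y}\leq^*g$ and $c(n)=y^g(n)$ for infinitely many $n$, then $r\in N_c$.}
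\end{equation}

(a) Let $Y\subseteq2^\omega$ have size ${<}\bfrak$. Cover $2^\omega$ by sets $N_{y_\alpha}$, $\alpha<\cov(\Nwf)$, and let $g_\alpha$ dominate $g_{r,y_\alpha}$ for all $r\in Y\cap N_{y_\alpha}$. As $\cov(\Nwf)<\cov(\Mwf)$, some $c$ is infinitely often equal to each $y_\alpha^{g_\alpha}$. By~\eqref{closed}, $Y\subseteq N_c$.

(b) Suppose that $\dfrak<\cov(\Nwf)$, and let $Y\subseteq\baire$ be non-meager of size $\nu=\non(\Mwf)>\dfrak$. There is a family $\mathcal A\subseteq[Y]^{\leq\dfrak}$ of size $\nu$ such that each member of $[Y]^{\leq\dfrak}$ is covered by countably many members of $\mathcal A$. For sets of size ${<}\aleph_{\omega_1}$ this follows by induction on the size. Under the other hypothesis, use $[\nu]^{\leq\dfrak}$ of the ground model.

For $A\in\mathcal A$ pick $r_A\notin\bigcup_{c\in A}N_c$. Assume that all the $r_A$ lie in some $N_y$. Let $D$ be a dominating family of size $\dfrak$, and for $g\in D$ pick $c_g\in Y$ infinitely often equal to $y^g$. For some $A\in\mathcal A$ the set $\{g\in D\mid c_g\in A\}$ is dominating, and then~\eqref{closed} contradicts the choice of $r_A$. Hence $\non(\Nwf)\leq\nu$.
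\end{proof}

\section{A game that builds probability laws}\label{sec:game}

\begin{definition}\label{template}
A \emph{template} consists of a finite set $\Theta$ of uncountable regular cardinals and finitely many \emph{types}. Each type $\tau$ has a kind and a non-empty set $J_\tau\subseteq\Theta$. There is exactly one type of kind $\kL$, whose set is $\Theta$, and exactly one of kind $\kD$, whose set is denoted by $J_\kD$. We require:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $\sigma$ has kind $\kR$ and $\tau$ has kind $\kW$, then $J_\sigma\cap J_\tau\neq\emptyset$.
\item\label{T2} If $\tau$ has kind $\kC$, then $J_\tau\cap J_\kD\neq\emptyset$. Moreover, for each $\sigma$ of kind $\kR$ or $\kE$, either $J_\sigma\subseteq J_\tau$ or $J_\sigma\cap J_\tau\cap J_\kD\neq\emptyset$.
\end{enumerate}
Let $\Lambda$ be the set of pairs $v=(\tau,a_v)$ with $a_v\in\prod_{\theta\in J_\tau}\theta$, and put $J_v=J_\tau$. Write $u\prec v$ if $a_u(\theta)<a_v(\theta)$ for all $\theta\in J_u\cap J_v$, and define $u\preceq v$ likewise with $\leq$.
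\end{definition}

Notice that $u\prec v\prec u$ when $J_u\cap J_v=\emptyset$. Fix a template. Let $X$ be the space of all $x=\langle x_v\mid v\in\Lambda\rangle$ where $x_v$ is a real of the kind of $v$. Sections~\ref{sec:game}--\ref{sec:ccc} prove the following.

\begin{theorem}\label{main}
There is a proper $\sigma$-ideal $\Iwf$ of Baire subsets of $X$ with ccc quotient such that, for each $v\in\Lambda$ and each Baire function $F$ on $X$ with support $S$, the following hold for $\Iwf$-almost all $x$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $F$ maps into $\baire$ and $u\prec v$ for all $u\in S$, then $x_v$ handles $F(x)$.
\item Let $\theta\in J_v$ be such that $a_u(\theta)<a_v(\theta)$ for all $u\in S$ with $\theta\in J_u$. If $v$ has kind $\kD$ and $F$ maps into $\baire$, then $x_v\not\leq^*F(x)$. If $v$ has kind $\kL$ and $F$ maps into $\prod_n[\omega]^{\leq2^n}$, then $\exists^\infty n\colon x_v(n)\not\subseteq F(x)(n)$.
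\end{enumerate}
\end{theorem}

The game may use auxiliary variables besides the members of $\Lambda$.

\begin{definition}\label{frame}
A \emph{frame} is a set $\Sf$ of at most $|\Lambda|$ \emph{variables}, taken from a fixed large set, with the following structure. Each variable has a \emph{label} in $\Lambda$, from which it inherits its type, its kind, $J_v$, $a_v$, $\prec$ and $\preceq$. There is a relation $\sqsubseteq$ contained in $\preceq$. A \emph{path} is a sequence $v_0\sqsubseteq\dots\sqsubseteq v_k$ with $k\geq0$; it is a \emph{$\theta$-path} if $\theta$ belongs to every $J_{v_l}$. Variables of kind $\kR$ or $\kE$ are called \emph{sources}. Each source $i$ has a set $\Kn(i)\subseteq\Sf$, of variables that may know it, such that
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} for any $\theta$, each $\theta$-path starting at $i$ ends in $\Kn(i)$;
\item\label{F2} if $u\in\Kn(i)$, $u\sqsubseteq v$ and $J_i\subseteq J_v$, then $v\in\Kn(i)$.
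\end{enumerate}
A frame $\Sf'$ \emph{extends} $\Sf$ if $\Sf$ is an induced substructure of $\Sf'$ and some retraction $\Sf'\to\Sf$ preserves labels and $\sqsubseteq$.
\end{definition}

We regard $\Lambda$ as a frame, with ${\sqsubseteq}={\preceq}$ and $\Kn(i)=\{v\mid v\not\prec i\}$. A set $Y\subseteq\Sf$ is \emph{closed} if $v\in Y$ whenever $u\in Y$, $u\sqsubseteq v$ and $v$ has kind $\kL$. We write $\cl Y$ for the closure. Each $\Kn(i)$ is closed. Thanks to the retraction, an extension creates no new paths of a given sequence of labels between old variables. In particular it does not change closures on the old frame.

Write $u\lhd v$ if $u\sqsubseteq v$ and $u\prec v$. Fix $\theta_*\in J_\kD$. Variables of kind $\kL$ or $\kD$ are \emph{ranked}, with \emph{rank} $a_v(\theta_*)$. Among them, $\lhd$ increases the rank.

\begin{definition}\label{position}
A \emph{position} $p$ consists of the following data.
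\begin{enumerate}[label=(P\arabic*)]
\item A frame $\Sf_p$, a \emph{height} $N_p<\omega$ and a rational $\varepsilon_p\in(0,1]$.
\item Finitely many \emph{inputs}. Each input $e$ has a non-empty finite range and a closed set $\Rd(e)\subseteq\Sf_p$ of \emph{readers}. A \emph{state} of $p$ assigns a value to every input.
\item Finitely many \emph{active} variables. In each state, an active variable has a \emph{stem}, that is, a finite sequence of digits. The stem depends only on the inputs that the variable reads, and its length does not depend on the state. Unranked variables have stems of length $N_p$. Stems of kind $\kD$ do not depend on the state.
\item For each active ranked $u$ and each state $s$, a finite set $\Fwf^p_u(s)$ of Baire functions into $\baire$ with supports in $\{v\mid v\lhd u\}$, called the \emph{promise} of $u$. For kind $\kD$ it is a singleton that does not depend on $s$. For kind $\kL$ it depends only on the inputs that $u$ reads, and its size is at most the length of the stem.
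\end{enumerate}
\end{definition}

\begin{definition}\label{rule}
A \emph{rule} for $p$ up to height $N\geq N_p$ consists of finitely many independent \emph{coins} (random variables with finite range and rational, possibly degenerate, laws) and of \emph{messages} $m_n\in\mathbb Z/K(n)$, for $n\in[N_p,N)$, which are functions of the coins. For each source $i$ active in $p$ and each $n\in[N_p,N)$, two of the coins \emph{belong to $i$ at level $n$}: a \emph{digit coin}, uniform on $\Sigma(n)$, and a \emph{pad} $\pi_{i,n}$, uniform on $\mathbb Z/K(n)$. We require:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $m_n$ does not depend on the coins of $i$ at levels ${<}n$.
\item\label{M2} If $i$ has kind $\kR$, then either $m_n$ does not depend on the coins of $i$ at level $n$, or $m_n-\pi_{i,n}$ does not depend on $\pi_{i,n}$.
\end{enumerate}
\end{definition}

We are about to define moves $p\to q$. Forcing \emph{from $p$} means forcing with the tree of finite sequences of moves starting at $p$. A generic play gives every variable an infinite sequence of digits. So, for each state $s$ of $p$, running its rules with independent coins produces a random point $x$. Its law is denoted by $\Pr_s$.

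A \emph{cut} selects, in each extension of a given frame, a set $E$ of ranked variables that is closed under ranked $\lhd$-predecessors, in such a way that membership does not change in further extensions. We use the cuts ``rank ${<}\alpha$'', and the cut \emph{generated by $S$}, which consists of the starting points of $\lhd$-paths of ranked variables ending in $S$. In the \emph{$E$-game}, only members of $E$ may be active among the ranked variables. We get $p\rs E$ from $p$ by deactivating the other ranked variables, and write $p\rs\alpha$ for the cut ``rank ${<}\alpha$''. The next definition is by recursion on $\alpha$ for these games.

\begin{definition}\label{move}
A \emph{move} $p\to q$ is given by a rule for $p$ up to height $N_q$, such that $\Sf_q$ extends $\Sf_p$, $\varepsilon_q\leq\varepsilon_p$, and the following hold.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} The inputs of $p$ remain inputs. Their reader sets keep their traces on $\Sf_p$, and inclusions between these sets are preserved.
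\item\label{V2} Each new input $e$ receives the value of a specified coin or message; several inputs may receive the same one. If it is a coin of the source $i$, then $\Rd(e)\cap\Sf_p\subseteq\Kn(i)$. Let $\kappa(s,s')$ be the resulting probability of passing from the state $s$ of $p$ to the state $s'$ of $q$.
\item\label{V3} Active variables remain active. From every state of $p$, almost surely: stems are end-extended; promises of kind $\kL$ increase under inclusion; promises of kind $\kD$ increase pointwise; and the new digits of each source active in $p$ are its digit coins.
\item\label{V4} Let $u$ be active in $p$, of rank $\alpha$, and let its digit $n$ be new in $q$. For states $s$ of $p$ and $s'$ of $q$, let $B_{s,s'}$ be the set of all $x$ such that, for some $F\in\Fwf^p_u(s)$, the number $F(x)(n)$ is not in (for kind $\kD$: exceeds) the digit $n$ of $u$ in the state $s'$. Then, for each $s$, the position $q\rs\alpha$ forces in its game that
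\[\textstyle\sum_{s'}\kappa(s,s')\Pr_{s'}(B_{s,s'})\leq\varepsilon_p2^{-n}.\]
\end{enumerate}
\end{definition}

A newly activated variable, even a source, may receive any stem allowed by Definition~\ref{position}. Also, a position does not record how its inputs were generated, and~\ref{V4} is required for every state $s$. Both features will be used repeatedly.

\begin{lemma}\label{basic}\
\begin{enumerate}[label=\rm(\alph*)]
\item Consecutive moves compose to a move.
\item Every move from $p\rs E$ in the $E$-game lifts to a move from $p$ that leaves the other ranked variables alone. If the ranked variables in the supports of $H_1,\dots,H_k$ lie in $E$, then $p$ forces a statement about the numbers $\Pr_s(H_l)$ iff $p\rs E$ forces it in the $E$-game.
\item $\Pr_s(H)$ depends only on the inputs read in the support of $H$.
\item Let $\delta>0$, and let $F$ be a Baire function with countable range such that the ranked part of its support lies in $E$. Then there are a move $p\to q$ lifted from the $E$-game, and a function $G$ of the digits that the variables in this support have in $q$, such that $q$ forces $\Pr_{s'}(F\neq G)<\delta$ on $\kappa(s,\cdot)$-average, for each state $s$ of $p$.
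\item The stem of an active $u$ of rank $\alpha$ can be lengthened by one digit, by a move that keeps the promise of $u$ and otherwise affects no variable of rank ${\geq}\alpha$. For kind $\kD$, the digit can be any large enough number. For kind $\kL$, it can be taken of size ${\leq}|\Fwf^p_u(s)|$.
\item Given $k$ and $\alpha$, there is a move affecting no variable of rank ${\geq}\alpha$, after which each active $u$ of kind $\kL$ and rank ${<}\alpha$ has a stem of length ${\geq}k(1+\max_s|\Fwf_u(s)|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue simultaneously, by induction on a bound for the ranks. One can always activate a variable and raise the height. So (e) implies that generic plays give infinite stems.

(a) Join the two rules. After a move, $\Pr_s=\sum_{s'}\kappa(s,s')\Pr_{s'}$. Thus the inequalities~\ref{V4} of the first move stay forced, and those of the second move are averaged.

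(b) Condition~\ref{V4} for a member of $E$ concerns only members of $E$ of smaller rank. By induction it means the same in both games. Hence moves can be restricted and lifted, and restriction of plays is a projection of forcing notions.

(c) New inputs are generated independently of the old ones, and reader sets do not change on old variables.

(d) In the extension, approximate $F$ by a function of finitely many digits with respect to the finitely many laws $\Pr_s$. This function can be taken constant outside a finite set, so it lies in the ground model. Now use (a) and (b).

(e) Apply (d) to the cut ``rank ${<}\alpha$'' and to the values at $n$ of the promised functions, where $n$ is the length of the stem. Take as the new digit the set of the predicted values or, for kind $\kD$, a bound for them over all states. For kind $\kL$ this digit is readable, because reader sets are closed.

(f) Apply (e) repeatedly to the finitely many variables of largest rank whose stems are too short. After that, the largest such rank has decreased.
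\end{proof}

\begin{definition}
Let $\Iwf$ consist of the Baire sets $H\subseteq X$ such that every position whose frame extends $\Lambda$ forces $\Pr_s(H)=0$ for all its states $s$.
\end{definition}

It is clear that $\Iwf$ is a proper $\sigma$-ideal.

\section{Genericity of the reals}\label{sec:gen}

In this section we prove (a) and (b) of Theorem~\ref{main}. Fix $v$, $F$ and $S$ as there. All frames extend $\Lambda$. By density, we may assume that $v$ is active in the given position $p$. To show that something happens for infinitely many $n$ almost surely, it suffices to find, for any such $p$ and any $\delta>0$, an arbitrarily large $n$ and a move forcing that it happens at $n$ with probability ${>}1-\delta$ from each state of $p$.

\begin{lemma}
Theorem~\ref{main}(a) holds for the kinds $\kL$ and $\kD$, and Theorem~\ref{main}(b) holds.
\end{lemma}

\begin{proof}
For (a), we can add $F$ to the promise of $v$: use Lemma~\ref{basic}(f) for kind $\kL$, and a pointwise maximum for kind $\kD$. Then~\ref{V4} and the Borel--Cantelli lemma apply.

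For (b), let $n$ be the length of the stem of $v$, which we may take large. If $v$ has kind $\kD$, then $v$ is not in the cut generated by $S$. Approximate $F(\cdot)(n)$ by Lemma~\ref{basic}(d) for this cut, and then give $v$ a digit larger than all the predicted values. If $v$ has kind $\kL$, we may assume that its promise has size ${<}n$. Lengthen the stem by Lemma~\ref{basic}(e), and put into the new digit one more number, given by a fresh coin that is uniform on a large set and is read by $\cl\{v\}$. Since $\cl\{v\}\cap S=\emptyset$, this number is independent of $F(x)(n)$.
\end{proof}

\begin{lemma}
Theorem~\ref{main}(a) holds for the kinds $\kE$ and $\kR$.
\end{lemma}

\begin{proof}
Fix a generic play from $p$, a state of $p$, and the values of all coins that do not belong to $v$. As $S\cap\Kn(v)=\emptyset$, the real $F(x)$ is now a Borel function of the messages. Write $x_v(n)=(\gamma_n,\beta_n)$.

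Let $v$ have kind $\kE$ and let $n\geq N_p$. When only the digit coin of $v$ at level $n$ varies, the messages above level $n$ are constant by~\ref{M1}. So $F(x)(n)$ takes at most $\prod_{m\leq n}K(m)$ values, and it equals $\gamma_n$ with probability ${\leq}2^{-n}$.

Let $v$ have kind $\kR$. For $n\geq N_p$ and $t\in T(n)$ put
\[y_{n,t}=\langle\beta_m(t^\frown\gamma\rs[n,m))\mid m\geq n\rangle,\qquad Y_n=\langle y_{n,t}\mid t\in T(n)\rangle .\]
For fixed $n$, the $y_{n,t}$ are independent and uniformly distributed. The array $Y_{n+1}$ splits into the independent blocks $Z_k=\langle y_{n+1,t^\frown k}\mid t\in T(n)\rangle$, $k<f(n)$, and $Y_n$ is determined by $\beta_n$ and $Z_{\gamma_n}$. Therefore, if $U$ is a function of the coins of $v$ at levels ${>}n$, then
\begin{equation}\label{contract}
\MI(Y_n;U)\leq\frac1{f(n)}\sum_{k<f(n)}\MI(Z_k;U)\leq\frac{\MI(Y_{n+1};U)}{f(n)} .
\end{equation}
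Fix $l$ and let $U_n=\langle m_j\mid n\leq j<l\rangle$. We show $\MI(Y_n;U_n)\leq1$ by downward induction on $n\leq l$. In the first case of~\ref{M2}, \eqref{contract} gives
\[\MI(Y_n;U_n)\leq(1+\ln K(n))/f(n)\leq1.\]
In the second case, $m_n$ is independent of $(Y_n,U_{n+1})$, and we apply~\eqref{contract} to $U_{n+1}$.

So $Y_{N_p}$ has finite mutual information with the sequence of all messages, and their joint law is absolutely continuous with respect to the product law. The real $\langle\beta_n(\gamma\rs n)\mid n<\omega\rangle$ is a fixed finite sequence followed by a fixed entry of $Y_{N_p}$. By Fubini's theorem, it avoids $N_{F(x)}$ almost surely.
\end{proof}

\begin{lemma}
Theorem~\ref{main}(a) holds for the kind $\kW$.
\end{lemma}

\begin{proof}
Let $n\geq N_p$ exceed the number of states and the number of active sources of $p$. Let $P$ be the set of active sources $i$ of kind $\kR$ with $v\in\Kn(i)$. Code the possible digits $n$ of $v$ by the members of $\mathbb Z/K(n)$. Extend $p$ to a position $p_1$ of height $n+1$, with $\varepsilon_{p_1}=\varepsilon_p/K(n)$ and the following new inputs:
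\begin{itemize}
\item the new digits of each active source $i$, read by $\cl\{i\}$;
\item the pads $\pi_{i,n}$ for $i\in P$, and an input $m\in\mathbb Z/K(n)$, all read by $\cl\{v\}$.
\end{itemize}
The digit $n$ of $v$ is the one coded by $m-\sum_{i\in P}\pi_{i,n}$. The other new digits of kinds $\kW$ and $\kC$ are empty. Choose a move $p_1\to q$ and an approximation $G$ of $F(\cdot)(n)\bmod b(n)$ as in Lemma~\ref{basic}(d), with error $\delta/K(n)$.

The set $\cl\{v\}$ misses $S$. If $i$ has kind $\kR$ and $\cl\{i\}$ meets $S$, then by~\ref{T1} there is a $\theta$-path from $i$ to $v$, so $i\in P$. Hence $G$ depends neither on $m$, nor on the pads $\pi_{i,n}$, nor on the digits $n$ of the sources of kind $\kR$ outside $P$ that are active in $p$.

Let $\varphi$ be the set of values that $G$ takes when the state of $p$ and the digit coins at levels ${<}n$ vary, all other coins being fixed. Then $|\varphi|\leq h(n)$. Compose the two steps, giving $m$ the value of the message
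\[m_n=(\text{the code of }\varphi)+\textstyle\sum_{i\in P}\pi_{i,n}.\]
This satisfies~\ref{M1} and~\ref{M2}. The estimates for $p_1\to q$ hold for each fixed value of $m$, and we lose at most a factor $K(n)$ by summing over these values. Thus $p\to q$ is a move, and it forces $(F(x)(n)\bmod b(n))\in x_v(n)$ with probability ${>}1-\delta$.
\end{proof}

\begin{lemma}
Theorem~\ref{main}(a) holds for the kind $\kC$.
\end{lemma}

\begin{proof}
Let $n\geq N_p$ exceed the number of states of $p$, and let $E$ be the cut generated by $S$. By Lemma~\ref{basic}(b) we may work in the $E$-game. Let $U$ be the union of $S$ and the supports of the promises of $p\rs E$. Let $Y$ consist of $v$ and of the active sources $i$ with $v\notin\Kn(i)$ and $J_i\not\subseteq J_v$.

Each member of $U$ is joined to $v$ by a $\lhd$-path whose inner vertices are ranked. It follows from~\ref{T2} that $\cl Y\cap U=\emptyset$. For $v$, look at a coordinate in $J_v\cap J_\kD$. For a source $i\in Y$, a point of $\cl\{i\}\cap U$ would give a $\theta$-path from $i$ to $v$, contrary to~\ref{F1}.

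Choose a move $p\rs E\to q$ with $N_q>n$ and an approximation $G$ of $F(\cdot)(n)$ with error $\delta$. In $q$, rename each $y\in Y$ as $\tilde y$, and treat the coins of the renamed sources as ordinary coins. Then add $y$ again as a duplicate of $\tilde y$, pulling back the frame structure and the reader sets along $y\mapsto\tilde y$. Activate $y$ with its stem from $p$, continued as follows.
\begin{itemize}
\item A source $y$ receives fresh coins, and its digit coins are read by $\cl\{y\}$.
\item Each new input of $q$ that is read in $S$ is duplicated, and the duplicate is read by $\cl\{v\}$. The digit $n$ of $v$ is the set of values that $G$ takes on these duplicates as the state of $p$ varies. Its other new digits are empty.
\end{itemize}
Call the result $q'$. If the inputs just added are viewed as independent uniform coins, then $q'$ is obtained by a move from the renamed $q$. None of these inputs is read in $U$. By Lemma~\ref{basic}(c), whatever their values, $q'$ forces the approximation of $F(\cdot)(n)$ and the inequalities~\ref{V4} for $p\rs E$.

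It remains to check~\ref{V2} for the duplicates. Suppose that $u\in S$ reads a coin of a source $i\notin Y$ active in $p$. Then $v\in\Kn(i)$, either by the definition of $Y$ or by~\ref{F2}. So $\cl\{v\}\subseteq\Kn(i)$, and $p\rs E\to q'$ is the required move.
\end{proof}

\section{The countable chain condition}\label{sec:ccc}

We start with two tools. The first allows us to regard one position as a continuation of several others.

\begin{definition}\label{simulation}
Let $t$ and $p$ be positions such that $\Sf_p$ extends $\Sf_t$. A \emph{simulation of $p$ from $t$} consists of a rule for $t$ up to height $N_p$ and, for each input $e$ of $p$, a function $f_e$ of the inputs of $t$, the coins and the messages, such that:
\begin{enumerate}[label=(\roman*)]
\item if $f_e$ depends on an input $\sigma$ of $t$, then $\Rd(e)\cap\Sf_t\subseteq\Rd(\sigma)$;
\item if $f_e$ depends on a coin of the source $i$ (other than through the messages), then $\Rd(e)\cap\Sf_t\subseteq\Kn(i)$;
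\item \ref{V3} holds when each $e$ is given the value $f_e$.
\end{enumerate}
As for a move, this gives transition probabilities $\kappa(s,s')$. We write $\widehat\Pr_s=\sum_{s'}\kappa(s,s')\Pr_{s'}$.
\end{definition}

A \emph{test} of $t$ is an inequality $\sum_sc_s\Pr_s(H_s)\leq a$ forced by $t$, where $c$ is a probability vector on the states of $t$ and the $H_s$ are Baire sets.

\begin{lemma}\label{transfer}
Fix a simulation of $p$ from $t$. If $\varepsilon_p$ is small enough, then $p$ forces the following: if all the inequalities in~\ref{V4} for the passage from $t$ to $p$ hold strictly, then every test of $t$ holds for $\widehat\Pr$.
\end{lemma}

\begin{proof}
Let $T$ be the number of assignments of values to the inputs of $t$, the coins and the messages. Assume $T\varepsilon_p\leq\varepsilon_t$. Suppose that a move $p\to q$ forces the hypothesis and the failure of some test, each with a fixed margin. By Lemma~\ref{basic}(d), we may assume that $q$ approximates each of the finitely many sets involved by a set determined by its stems, with an error $\delta$ such that $T\delta$ is much smaller than the margins.

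Add to $q$, as unused inputs, the inputs of $t$ and the coins and messages of the simulation. An input $\sigma$ of $t$ gets the largest closed reader set whose trace on $\Sf_t$ is $\Rd(\sigma)$. A coin of $i$ gets the largest one whose trace is $\Kn(i)$. The others are read by all variables. Call this position $q^+$.

If the added inputs are viewed as independent uniform coins, then $q\to q^+$ is a move. So, for each assignment to them, $q^+$ forces the approximations with error $T\delta$, and the inequalities~\ref{V4} of $p\to q$ with $T\varepsilon_p$ in place of $\varepsilon_p$.

Identify the range of each input $e$ of $p$ with a cyclic group, and replace $e$ by the input $e-f_e$, with the same readers. Every reader of $e$ reads the arguments on which $f_e$ depends, and by~\ref{V1} this remains so in all later positions. Hence this change of variables does not change the game.

Now generate the inputs $e-f_e$ by coins with constant value $0$, and the other inputs by the rules of the simulation and of $p\to q$. This makes $t\to q^+$ a move. Condition~\ref{V4} holds for the digits of $p$ by the margins, and for the later digits because $T\varepsilon_p\leq\varepsilon_t$. This move forces the failure of a test of $t$, a contradiction.
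\end{proof}

The second tool is a planting argument, proved by the second moment method. Let $\Cwf$ be a finite set, identified with a subset of a finite field $\F$, and let $1\leq k\leq|\Cwf|$. The Reed--Solomon code $Z_k\subseteq\F^\Cwf$ consists of the restrictions to $\Cwf$ of the polynomials of degree ${<}k$. Any $k$ coordinates of a codeword can be prescribed, and they determine it.

Let $V_A$ ($A\in\Cwf$) be non-empty finite sets, and let $\ell\in\prod_AV_A$. \emph{Planting $\ell$} means choosing a uniform \emph{center} $z\in Z_k$ and \emph{tables} $T_A\colon\F\to V_A$ with $T_A(z_A)=\ell_A$, all other entries being independent and uniform.

\begin{lemma}\label{plant}
Let $\eta>0$, and let $\F$ be large enough in terms of $\eta$, $|\Cwf|$ and the $|V_A|$. For each $Q\subseteq\Cwf$ with $|Q|\leq k$, one can compute a center and tables from $\ell$ and an independent random seed so that, for every $\ell$, their law is within $\eta$ of planting $\ell$, and for each value of the seed:
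\begin{enumerate}[label=\rm(\alph*)]
\item if $A\in Q$, then $T_A$ does not depend on $\ell$, and $z_A$ depends only on $\ell_A$;
\item if $A\notin Q$, then each entry of $T_A$ is either constant or identically $\ell_A$.
\end{enumerate}
For $Q=\emptyset$ we can use planting itself, with a center that does not depend on $\ell$.
\end{lemma}

\begin{proof}
Extend $Q$ to a set $Q'$ of size $k$. Choose independent uniform points $y_A(w)\in\F$ for $A\in Q$ and $w\in V_A$, and $y_A\in\F$ for $A\in Q'\smallsetminus Q$. For $\bar w\in\prod_{A\in Q}V_A$, let $z(\bar w)$ be the codeword with the coordinates $y_A(w_A)$ and $y_A$ on $Q'$. Start with uniform tables. For $A\in Q$, write $w$ at $y_A(w)$ in $T_A$. For $A\notin Q$, write $\ell_A$ at all the places $z(\bar w)_A$ in $T_A$. Conflicts are resolved in a fixed order. Put $z=z(\ell\rs Q)$. Then (a) and (b) hold.

Fix $\ell$. The center $z$ is uniform. Given $z$, each writing either always puts $\ell_A$ at $z_A$, or has a uniformly distributed place. For $A\notin Q'$ this is because the Lagrange coefficients at $A$ are non-zero. Call the writings of the second sort \emph{stray}. Their number is bounded by some $m$ that does not depend on $\F$. With probability ${\geq}1-m/|\F|$ no stray writing hits the center, and we cancel those that do.

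Given the stray places, the tables have a density $D\leq C=\max_A|V_A|^m$ with respect to planting. If two choices of stray places are disjoint, then their densities satisfy $\int DD'=1$. Two independent choices are disjoint with probability ${\geq}1-m^2/|\F|$. So the average density $\bar D$ satisfies $\int(\bar D-1)^2\leq Cm^2/|\F|$, which tends to $0$.
\end{proof}

\begin{theorem}\label{ccc}
The algebra of Baire subsets of $X$ modulo $\Iwf$ is ccc.
\end{theorem}

The rest of the section is devoted to the proof. Assume that $\mathcal A$ is an uncountable family of Baire sets outside $\Iwf$ whose pairwise intersections are in $\Iwf$. Let $M$ be a countable elementary submodel of a large $H(\chi)$ that contains $\mathcal A$ and the game. Fix $H\in\mathcal A\smallsetminus M$. The members of $\rho=\Lambda\cap M$ are called \emph{roots}.

Some position forces that $H$ has probability above a fixed positive number. Approximate $H$ by Lemma~\ref{basic}(d) and condition on the approximating event. This gives a position $t_0$, with at least one input and with a frame extending $\Lambda$, that has a test
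\begin{equation}\label{test0}
\textstyle\sum_sc_s\Pr_s(X\smallsetminus H)\leq1/4 .
\end{equation}
By Lemma~\ref{basic}(f) we may assume that its stems of kind $\kL$ are at least twice as long as the sizes of the promises.

We want to run two reflections of $t_0$ in the same state. The obstacle is that each of the two reflections of $H$ may depend on the variables of the other one, and these variables would then reveal inputs that they are not allowed to read. We therefore surround both by decoys.

\subsection*{Padding}

A \emph{system} consists of a position $t$, a finite set $I$ of \emph{slots} and, for $j\in I$, an isomorphism $\iota_j$ from $\Lambda$ onto a frame that $\Sf_t$ extends, with $\iota_j\rs\rho$ the identity. The \emph{items} of $t$ are its inputs and its active sources. The \emph{scope} $\Sc(e)$ of an item is $\Rd(e)$ or $\Kn(e)$, respectively.

We build systems $(t_g,I_g)$ for $g\leq G$, starting from $t_0$ with $I_0=\{0,1\}$ and $\iota_0=\iota_1$ the identity. The steps are grouped into \emph{rounds}. Each round has a \emph{threshold} $\alpha$, and variables of rank ${\geq}\alpha$ are \emph{retired}. In the first round nothing is retired. We maintain the following.
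\begin{equation}\label{room}
\parbox{0.82\linewidth}{Each active root $u$ of kind $\kL$ that is not retired has a stem of length at least $|I_g|\cdot\max_s|\Fwf_u^{t_g}(s)|$.}
\end{equation}

At the start of a round each item is put into a \emph{class} of its own. Let $\Cwf$ be the set of classes. Items created during the round either join one of these classes or are \emph{neutral}. The round has one step for each \emph{dimension} $k=|\Cwf|,\dots,1$, in this order.

We describe the step of dimension $k$ from $(t,I)=(t_g,I_g)$. Choose $\eta_g>0$ with $\eta_g\leq\eta_{g-1}/2$ if $g>0$, and $\eta_g<\varepsilon_t2^{-l}/16$, where $l$ bounds the lengths of the stems of $t$. Let $V_A$ be the set of assignments to the inputs of class $A$, and choose $\F$ by Lemma~\ref{plant} for $\eta=\eta_g/|I|$. For $v\in\Sf_t$, let $P(v)$ be the set of classes having an item whose scope contains $v$. For $j\in I$ and $z\in\F^\Cwf$ put
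\[
\phi_{j,z}(v)=\begin{cases}v&\text{if $v\in\rho$,}\\(j,v,z\rs P(v))&\text{otherwise.}\end{cases}
\]
The \emph{padded position} $t^+$ has the height of $t$ and $\varepsilon_{t^+}=\varepsilon_t/2$. Its other data are as follows.

\emph{Frame.} It is the union of the images of all $\phi_{j,z}$, with the inherited labels and the union of the images of $\sqsubseteq$. Let $\psi$ be its projection onto $\Sf_t$. Suppose that $i'$ is a copy of a source $i\notin\rho$ that has a class. Then $\Kn(i')$ is the least set satisfying~\ref{F1} and~\ref{F2} that contains $\phi_{j,z}[\Kn(i)]$ whenever $\phi_{j,z}(i)=i'$. For every other source $i'$, let $\Kn(i')=\psi^{-1}[\Kn(\psi(i'))]$. In both cases $\psi[\Kn(i')]\subseteq\Kn(\psi(i'))$. So this frame extends the image of each $\phi_{j,z}$, which is isomorphic to $\Sf_t$.

\emph{Inputs.} A neutral input $e$ is kept, with readers $\psi^{-1}[\Rd(e)]$. An input $e$ of class $A$ is kept as an \emph{original}, with readers $\cl(\Rd(e)\cap\rho)$. It also gets \emph{copies} $e_{j,y}$ for $j\in I$ and $y\in\F$, with readers
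\[\cl\{\phi_{j,z}(v)\mid v\in\Rd(e)\smallsetminus\rho,\ z_A=y\}.\]
Finally, for $j\in I$ and $A\in\Cwf$ there is a \emph{pointer} $c_{j,A}\in\F$, of class $A$, with readers $\cl\{v\in\rho\mid A\in P(v)\}$. Originals and copies of items keep their class.

\emph{Stems and promises.} The active variables are the images of the active ones. For $v\notin\rho$, the variable $\phi_{j,z}(v)$ computes the stem of $v$, using $e_{j,z_A}$ in place of each input $e$ of class $A$. If it has kind $\kL$, it computes the promise of $v$ in the same way and transports it by $\phi_{j,z}$. This is well defined, because $w\sqsubseteq v$ implies $P(w)\subseteq P(v)$ for such $v$. A variable of kind $\kD$ promises the maximum of the images of the old promise under all $\phi_{j,z}$ that produce this variable. Roots keep their stems.

If a root $u$ of kind $\kL$ is not retired, then its promise is the union over $j\in I$ of the images of its old promise under $\phi_{j,z}$, where $z\rs P(u)$ is given by the pointers $c_{j,A}$. This is allowed by~\eqref{room}. If $u$ is retired, its promise becomes empty.

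\smallskip
Put $I_{g+1}=I\times Z_k$ and $\iota_{(j,z)}=\phi_{j,z}\circ\iota_j$. We call $j$ the \emph{parent} of $(j,z)$. By Lemma~\ref{basic}(f), choose a move $t_g^+\to t_{g+1}$ that affects no retired variable and restores~\eqref{room}. A new input that receives a coin of a source of class $A$ joins the class $A$. All other new items are neutral.

If all active ranked variables are retired at the start of a round, we use trivial moves and this round is the last. Otherwise, the next threshold is the largest rank of an active variable that is not retired at the end of the round. The thresholds decrease, so the construction ends at some $(t_G,I_G)$.

\subsection*{The experiment}

Starting from a state of $t_0$, we generate random states of all these positions. Along the way, each slot is declared \emph{alive} in certain classes. At the start of a round all slots are alive in all classes.

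Given a state of $t_g$, that is, some $\ell\in\prod_AV_A$ together with values of the neutral inputs, we plant $\ell$ independently for each $j\in I_g$. Let $z^j$ be the center. The copies $e_{j,y}$ receive their values from the tables. Originals and neutral inputs keep their values. We put $c_{j,A}=z^j_A$ if $j$ is alive in $A$, and $c_{j,A}=0$ otherwise. The slot $(j,z)$ is alive in $A$ iff $j$ is alive in $A$ and $z_A=c_{j,A}$. Then the rule of $t_g^+\to t_{g+1}$ produces a state of $t_{g+1}$.

The \emph{line} of a slot $j$ passes from $j$ to $(j,z^j)$, and so on up to a slot of $I_G$. The two \emph{main lines} are those of $0,1\in I_0$. Their slots are alive in all classes. Hence, along a main line, stems are end-extended and promises increase, except for the promises of retired roots of kind $\kL$.

A \emph{viewpoint} consists of a number $g$ not beyond the start of the last round, values of all centers chosen before $t_g$, one of the main lines, and values of all later centers on this line. The slots on this line are called \emph{own} slots, and we identify $\Sf_{t_g}$ with its images along the line. The experiment can be run from any state of $t_g$ with these centers fixed.

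The \emph{complete rounds} are those that start at $t_g$ or later, and $\alpha(g)$ is the threshold of the first of them. The items of $t_g$ are the \emph{secrets}. For a secret $\sigma$ and the own slot $o\in I_g$, put
\[\sigma^*=\bigcup\{B\in M\mid B\subseteq\Lambda,\ \iota_o[B]\subseteq\Sc(\sigma)\}.\]

\begin{lemma}\label{local}
Fix a viewpoint. The states of $t_g^+,t_{g+1},\dots,t_G$ can be generated from any state of $t_g$ by using a rule for $t_g$, so that the following hold. Here \emph{public} coins are those that do not belong to a source.
\begin{enumerate}[label=\rm(\alph*)]
\item The moves are run with their own rules, and own slots are planted exactly. Given the past, the padding of $t_{g'}$ is within $\eta_{g'}$ of the experiment.
\item Each input $e$ of $t_G$ is a function of public coins, messages and at most one secret $\sigma$ (of its coins, if $\sigma$ is a source). When $\sigma$ occurs, $\Rd(e)\cap\Sf_{t_g}\subseteq\Sc(\sigma)$, and $\iota_j^{-1}[\Rd(e)]\subseteq\sigma^*$ for each $j\in I_G$ other than the own slot.
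\item The line of any slot present at the end of a complete round depends only on public coins.
\end{enumerate}
\end{lemma}

\begin{proof}
Join the rules of all the later moves. The coins of a secret source are those of its images along the own line. All other coins are public, and we add public coins to serve as seeds. Conditions~\ref{M1} and~\ref{M2} are inherited.

At the first step of the first complete round, call every slot other than the own one \emph{exposed}. At a step of a complete round that is not the first step of that round, call a slot \emph{exposed} if it differs from the own slot but has the same parent. No other slots are exposed.

At a step of dimension $k$, an exposed slot is alive in at most $k$ classes. Indeed, either $k=|\Cwf|$, or this follows because distinct members of $Z_{k+1}$ agree in at most $k$ places. For an exposed slot, use Lemma~\ref{plant} with $Q$ the set of classes in which it is alive. For all other slots, plant with public centers. This gives (a). It also gives (c), because the lines in (c) never meet an exposed slot.

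Say that a secret \emph{taints} itself, and propagate taints as follows.
\begin{itemize}
\item A tainted source passes its taint to its image on the own line, and to the inputs that receive its coins.
\item A tainted input keeps its taint, and passes it to the copies to which its value is written.
\item In a complete round, a pointer has the taint, if any, of the item that started its class.
\end{itemize}
For an exposed $j$ that is alive in $A$, no copy $e_{j,y}$ of class $A$ is tainted, by Lemma~\ref{plant}(a). For the own slot $o$, only the copies $e_{o,z^o_A}$ can be tainted. For the remaining pairs $(j,A)$, we count all copies of a tainted input as tainted.

Each input is a function of public coins, messages and its taint. For a pointer $c_{j,A}$ this holds because being alive in $A$ depends only on earlier pointers of class $A$, and, if $j$ is alive in $A$, then $z^j_A$ depends only on the seed and on inputs of class $A$. In a complete round, every tainted item has a class and shares the taint of the item that started this class.

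The map $\psi$ sends the scopes of originals, copies and neutral items into the old scopes. The roots that read a pointer lie in the scope of the item that started its class. Together with~\ref{V1} and~\ref{V2}, this gives by induction
\begin{equation}\label{own}
\Sc(e)\cap\Sf_{t_g}\subseteq\Sc(\sigma)\quad\text{for every item $e$ tainted by $\sigma$.}
\end{equation}
Call such an item \emph{clean at $j$} if $\iota_j^{-1}[\Sc(e)]\subseteq\sigma^*$. We prove the following by induction on the steps of the complete rounds.
\begin{equation}\label{descent}
\parbox{0.82\linewidth}{After the step, a tainted item of class $A$ is clean at every slot, except possibly at the slots $(o,z)$ with $z_A=z^o_A$, where $o$ was the own slot before the step.}
\end{equation}
For $k=1$ the only exception is the new own slot. So~\eqref{own} and~\eqref{descent} imply (b). The induction hypothesis yields that, before a step, a tainted item of class $A$ is clean at each $j\neq o$, unless $j$ is exposed and alive in $A$. At the first step of the first complete round this is vacuous.

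A tainted source that is a root is clean everywhere, since its set $\Kn$ in $\Lambda$ belongs to $M$. Let $e$ be any other item of $t^+$ tainted by $\sigma$. Each member of $\Sc(e)$ is the end of a path witnessing that it belongs to the closure defining $\Sc(e)$.

Suppose that such a path ends at $\iota_{j'}(v)$ and contains a root $y$. Let $B$ be the set of ends of all paths in $\Lambda$ that start at $y$ and have the same sequence of types as the part of our path from $y$ on. Then $B\in M$, and $v\in B$, as one sees by taking labels. The embedding of the own slot maps each of these paths to one that can replace that part of our path. So it maps $B$ into $\Sc(e)$, and $v\in\sigma^*$ by~\eqref{own}.

This settles the originals and the pointers. Now let $e$ be a copy, for the slot $j$ and the coordinate $y\in\F$, of an item $e_0$ of class $A$. A witnessing path without roots consists of variables $(j,w,z\rs P(w))$ with $A\in P(w)$ and $z_A=y$. So $e$ is clean at all slots except perhaps the slots $(j,z)$ with $z_A=y$. If $j=o$, then $y=z^o_A$, which is the allowed exception. If $j\neq o$, then $e$ is an input. Since it is tainted, $j$ is not both exposed and alive in $A$. Hence $e_0$ is clean at $j$, and applying $\psi$ shows that $e$ is clean at each $(j,z)$.

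Finally, by~\ref{V2}, the tainted inputs added by the move are clean wherever their sources are. This proves~\eqref{descent}.
\end{proof}

\subsection*{Realizing the slots}

Let $\xi\in I_G$. Following the ancestors of $\xi$, regard all the earlier frames as subframes of $\Sf_{t_G}$, and identify $\Lambda$ with $\iota_\xi[\Lambda]$. The whole construction then becomes a finite sequence of positions and moves on frames extending $\Lambda$, whose first position has the test~\eqref{test0} for $H$.

There are finitely many viewpoints. For each viewpoint and each secret $\sigma$, we choose $B_\sigma\in M$ with $B_\sigma\subseteq\sigma^*$ such that
\begin{equation}\label{Bsigma}
\iota_j^{-1}\bigl[\cl\{v\in\Rd(e)\mid v\text{ is active}\}\bigr]\subseteq B_\sigma
\end{equation}
whenever $e$ is an input of $t_G$ in which $\sigma$ occurs and $j\in I_G$ is not the own slot. This is possible. By Lemma~\ref{local}(b) the sets on the left lie in $\sigma^*$, and all but finitely many of their members have kind $\kL$. The part of $\sigma^*$ of kind $\kL$ is a subset of a finite product of ordinals, so it has finitely many minimal elements. Each of them lies in a closed set from $M$ that is contained in $\sigma^*$.

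By elementarity we choose in $M$, successively for each $\xi\in I_G$, a \emph{replica} of the sequence associated with $\xi$, together with a set $H^\xi\in\mathcal A$ in place of $H$. We require that the replica have:
\begin{itemize}
\item the same finite data (inputs, rules, stems, numerical parameters, the pattern of inclusions among promises, and the order of the ranks of active variables) and the same active roots;
\item the same relations between consecutive frames and promises, and the corresponding moves and tests;
\item the inclusions $B_\sigma\subseteq\Sc(\sigma)$, and the inclusions $\Rd(e)\cap\Sf_{t_g}\subseteq\Sc(\sigma)$ of Lemma~\ref{local}(b), for the viewpoints with own slot $\xi$;
\item the inclusions~\eqref{Bsigma} with $j=\xi$, for the other viewpoints.
\end{itemize}
These are finitely many demands with parameters in $M$, and the original sequence satisfies them. The set $H$ and the active members of $\Lambda\smallsetminus\rho$ lie outside $M$. So we can also make the $H^\xi$ pairwise distinct, and ensure that different replicas have no active variables in common other than the active roots. After renaming, their frames $\Sf^\xi$ intersect pairwise in $\Lambda$.

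We define a position $p$ of height $N_{t_G}$. Its frame is the union of the $\Sf^\xi$. It retracts onto $\Sf^\xi$ by sending each variable outside $\Sf^\xi$ to its label. For a source in $\Lambda$, the set $\Kn$ is the union of its sets in the $\Sf^\xi$. For a source in $\Sf^\xi\smallsetminus\Lambda$, it is the preimage of its set in $\Sf^\xi$ under the retraction. This gives a frame extending every $\Sf^\xi$.

The active variables of $p$ are those of the replicas of $t_G$. All replicas use the same inputs, namely those of $t_G$, and they keep their stems. The reader set of an input is the closure of the set of its active readers in all the replicas. The active variables other than the common active roots keep their promises. An active root of kind $\kD$ promises the maximum of its promises in the replicas.

Let $u$ be an active root of kind $\kL$, and let $(t_{g(u)},I_{g(u)})$ be the system at the end of the last round in which $u$ was not retired. We add an input, the \emph{record} of $u$, read by $\cl\{u\}$. It names a descendant in $I_G$ of each $j\in I_{g(u)}$. The promise of $u$ in $p$ is the union, over the named slots $\xi$, of the promises of $u$ in the $\xi$-replicas of $t_{g(u)}$. The inputs that determine these promises were kept and are still read by $u$, and the size is allowed by~\eqref{room}. In the experiment, the record names the ends of the lines. Thus the experiment produces a random state $s^*$ of $p$.

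Fix a viewpoint whose own slot in $I_G$ is $\xi$. Lemma~\ref{local} gives a simulation of $p$ from the $\xi$-replica of $t_g\rs\alpha(g)$. The records of roots of rank ${<}\alpha(g)$ are public by Lemma~\ref{local}(c). The other records are given fixed values, which by Lemma~\ref{basic}(c) does not affect sets whose supports have ranks below the replica of $\alpha(g)$. Definition~\ref{simulation}(iii) holds because the own line is a main line and is planted exactly.

To check (i) and (ii) of Definition~\ref{simulation}, let $\sigma$ occur in the input $e$. The closure of the active readers of $e$ in the replica $\xi$ meets the replica of $\Sf_{t_g}$ inside $\Sc(\sigma)$, by Lemma~\ref{local}(b). A closure path from an active reader in another replica can enter $\Sf^\xi$ only through $\Lambda$. By~\eqref{Bsigma} it enters in $B_\sigma$, which is contained in the closed set $\Sc(\sigma)$.

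Finally, choose $\varepsilon_p$ so small that Lemma~\ref{transfer} applies to all these simulations.

\subsection*{End of the proof}

The \emph{relevant} test of $t_0$ is~\eqref{test0}. For $g>0$, the \emph{relevant} tests of $t_g$ are the inequalities~\ref{V4} of the move $t_{g-1}^+\to t_g$. By the choice of the thresholds, the ranked variables in their supports have ranks ${<}\alpha(g)$. So they are tests of $t_g\rs\alpha(g)$. The moves of the last round have no such tests. From now on we work in a generic extension obtained by forcing from $p$.

\begin{clm}\label{final}
Let $\sum_sc_s\Pr_s(H_s)\leq a$ be a relevant test of $t_g$. Fix a viewpoint at $g$ with own slot $\xi\in I_G$, and let $\mathbb E_s$ be the expectation in the experiment started at the state $s$ of $t_g$. Then
\[\textstyle\sum_sc_s\,\mathbb E_s\bigl[\Pr_{s^*}(H_s^\xi)\bigr]\leq a+2\eta_g,\]
where $H_s^\xi$ is the replica of $H_s$.
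\end{clm}

\begin{proof}
We use downward induction on $g$. The simulation is within $\sum_{g'\geq g}\eta_{g'}\leq2\eta_g$ of the experiment. By Lemma~\ref{transfer}, it is therefore enough to show that the inequalities~\ref{V4} hold strictly for the simulation.

Consider a ranked variable active in $t_g\rs\alpha(g)$, and one of its new digits $n$. This digit was added to its image on the own line by a move $t_{g'}^+\to t_{g'+1}$ with $g'\geq g$. Condition on the simulation up to the state of $t_{g'}^+$. The promise in that state is at least as strong as the image of the promise in $t_g$. The inequality~\ref{V4} for that state and for the digit $n$ is a relevant test of $t_{g'+1}$, with bound $\varepsilon_{t_{g'}}2^{-n}/2$.

The next state is generated by the rule of this move, and the rest of the simulation is within $2\eta_{g'+1}$ of the experiment. By the induction hypothesis, the conditional probability that the promise fails at $n$ is at most
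\[\varepsilon_{t_{g'}}2^{-n}/2+4\eta_{g'+1}<\varepsilon_{t_{g'}}2^{-n}\leq\varepsilon_{t_g}2^{-n}.\]
Averaging gives the required inequality.
\end{proof}

Now run the experiment from a state of $t_0$ chosen according to the vector $c$ of~\eqref{test0}. Let $\xi_0\neq\xi_1$ be the ends of the two main lines. Apply Claim~\ref{final} with $g=0$, and average over the centers on the own line. For $l\in\{0,1\}$ we get
\[\mathbb E\bigl[\Pr\nolimits_{s^*}(X\smallsetminus H^{\xi_l})\bigr]\leq1/4+2\eta_0<1/2 .\]
Hence $\Pr_{s^*}(H^{\xi_0}\cap H^{\xi_1})>0$ for some outcome of the experiment. But $H^{\xi_0}$ and $H^{\xi_1}$ are distinct members of $\mathcal A$, so their intersection is in $\Iwf$. This contradiction proves Theorem~\ref{ccc}, and with it Theorem~\ref{main}.\qed

\section{Applications to Cicho\'n's diagram}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By first adding $\lambda$ Cohen reals, we may assume that $\cfrak=\lambda$. Let $\Theta=\{\theta_1,\dots,\theta_8\}$; intervals are taken in $\Theta$. Besides the type of kind $\kL$, we use the type of kind $\kD$ with $J_\kD=[\theta_3,\theta_6]$, and one type for each set in the following table.
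\begin{center}
\begin{tabular}{l|l|l}
 & kind $\kR$ & kind $\kW$\\\hline
$\theta_2\leq\theta_7$ & $[\theta_2,\theta_7]$ & $\{\theta_2\}$, $\{\theta_7\}$\\
$\theta_7<\theta_2$ & $\{\theta_2\}$, $\{\theta_7\}$ & $[\theta_7,\theta_2]$
\end{tabular}
\qquad
\begin{tabular}{l|l|l}
 & kind $\kE$ & kind $\kC$\\\hline
$\theta_4\leq\theta_5$ & $[\theta_4,\theta_5]$ & $\{\theta_4\}$, $\{\theta_5\}$\\
$\theta_5<\theta_4$ & $\{\theta_4\}$, $\{\theta_5\}$ & $[\theta_5,\theta_4]$
\end{tabular}
\end{center}

Condition~\ref{T1} is clear, so we check~\ref{T2}. If $\theta_4\leq\theta_5$, then both $\theta_4$ and $\theta_5$ belong to the sets of kinds $\kD$, $\kR$ and $\kE$. Assume that $\theta_5<\theta_4$, and let $J=[\theta_5,\theta_4]$. Then $\max\{\theta_3,\theta_5\}\in J\cap J_\kD$, and $J$ contains the sets of kind $\kE$. If $\theta_5\leq\theta_2$ and $\theta_7\leq\theta_4$, then $J$ contains the sets of kind $\kR$ as well. Otherwise $\theta_2<\theta_5$ or $\theta_4<\theta_7$. In either case~\eqref{restr} gives $\theta_2\leq\theta_7$, $\theta_3\leq\theta_7$ and $\theta_2\leq\theta_6$. So $\max\{\theta_2,\theta_3,\theta_5\}$ lies in $[\theta_2,\theta_7]\cap J\cap J_\kD$.

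Force with the algebra of Baire subsets of $X$ modulo the ideal $\Iwf$ of Theorem~\ref{main}. It adds a point $x$ that lies in a ground model Baire set iff the class of this set is in the generic filter. Since the algebra is ccc, every real of the extension is $F(x)$ for a Baire function $F$ of the ground model. There are $\lambda$ such functions, so $\cfrak=\lambda$.

Let $\tau$ be a type. By the ccc, any fewer than $\min J_\tau$ reals have supports inside one ground model subset of $\Lambda$ of size ${<}\min J_\tau$. By regularity, some $v$ of type $\tau$ satisfies $u\prec v$ for all $u$ in this set. Then $x_v$ handles all these reals, by Theorem~\ref{main}(a). There are $\max J_\tau$ variables of type $\tau$. By Fact~\ref{char}, the pair $(\mathfrak x,\mathfrak y)$ of the kind of $\tau$ satisfies
\[\min J_\tau\leq\mathfrak x\qquad\text{and}\qquad\mathfrak y\leq\max J_\tau.\]
The table now gives $\cov(\Nwf)=\theta_2$, $\non(\Nwf)=\theta_7$, $\non(\Mwf)=\theta_4$ and $\cov(\Mwf)=\theta_5$. The kinds $\kL$ and $\kD$ give $\theta_1\leq\add(\Nwf)$, $\cof(\Nwf)\leq\theta_8$, $\theta_3\leq\bfrak$ and $\dfrak\leq\theta_6$.

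For the converse inequalities, let $\theta\in J_\kD$, and pick $v_\alpha$ of kind $\kD$ with $a_{v_\alpha}(\theta)=\alpha$ for each $\alpha<\theta$. By Theorem~\ref{main}(b), each real dominates $x_{v_\alpha}$ for only boundedly many $\alpha$. Hence $\bfrak\leq\theta\leq\dfrak$.

Likewise, let $\theta\in\Theta$ and pick the $v_\alpha$ of kind $\kL$. Each member of $\prod_n[\omega]^{\leq2^n}$ eventually contains $x_{v_\alpha}$ for only boundedly many $\alpha$. On the other hand, if we code finite sets by integers, then any real of kind $\kL$ that handles the codes of some of the $x_{v_\alpha}$ yields a slalom of width ${\leq}n^2$ that eventually contains them. By the characterization of $\add(\Nwf)$ and $\cof(\Nwf)$ through slaloms~\cite[Thm.~2.3.9]{BJ}, we obtain $\add(\Nwf)\leq\theta\leq\cof(\Nwf)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The first assertion combines Theorems~\ref{thmA} and~\ref{thmB}. Among the $61$ strict orders, condition~\eqref{restr} fails for exactly four. Two of them have
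\[\cov(\Nwf)<\cov(\Mwf)<\non(\Nwf)<\bfrak,\]
and differ in the order of $\dfrak$ and $\non(\Mwf)$. The other two have
\[\dfrak<\cov(\Nwf)<\non(\Mwf)<\non(\Nwf),\]
and differ in the order of $\bfrak$ and $\cov(\Mwf)$. All four satisfy $\cov(\Mwf)<\non(\Mwf)$, and Theorem~\ref{thmB} excludes them when $\cfrak<\aleph_{\omega_1}$. By Theorem~\ref{thmA}, each of the other $57$ can be forced over a model of GCH with the values $\aleph_1,\dots,\aleph_{10}$.
\end{proof}

\section{Open problems}\label{sec:open}

Our templates are built from regular cardinals, and we have not treated singular values other than that of $\cfrak$.

\begin{question}
Which assignments with singular values can be forced together with $\aleph_1<\add(\Nwf)$ and $\cov(\Mwf)<\non(\Mwf)$?
\end{question}

Let $\mathcal{SN}$ be the strong measure zero ideal. In view of~\cite{BCM2,CRS}, we ask:

\begin{question}
Can the four cardinal characteristics of $\mathcal{SN}$ be added, as further distinct values, to the orders of Corollary~\ref{corC} with $\cov(\Mwf)<\non(\Mwf)$?
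\end{question}

The construction adds slaloms over small sets, but not generics for arbitrary small ccc posets.

\begin{question}
Is Cicho\'n's maximum with $\cov(\Mwf)<\non(\Mwf)$ consistent with $\mathsf{MA}_{\aleph_1}$?
\end{question}

\end{document}
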